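\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{A Single-Exponential Threshold for the Existence of Steiner Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The existence of Steiner systems is one of the oldest problems in design theory. A Steiner system S$(t,k,n)$ is known to exist whenever $n$ satisfies the divisibility conditions and is at least some threshold $n_0(t,k)$. The known general bound on this threshold is doubly exponential in $t$. Keevash asked whether $\log n_0(t,k)=O\big(\binom kt\big)$, with an absolute implied constant. We prove that the answer is positive. In particular, an S$(t,t+1,n)$ exists for every admissible $n\ge 2^{Ct}$, where $C$ is an absolute constant. We also show that $\log n_0(t,k)$ is bounded by a fixed polynomial in $k$. The systems are constructed from H-designs, orthogonal arrays, trades, and subset sums in finite abelian groups.
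\end{abstract}

\section{Introduction}
\label{sec:intro}

A \emph{Steiner system} S$(t,k,n)$ is a family of $k$-subsets (\emph{blocks}) of an $n$-set which covers every $t$-subset exactly once. If it exists, then $\binom{k-i}{t-i}$ divides $\binom{n-i}{t-i}$ for $0\le i\le t$. An order $n$ with this property is called \emph{admissible}. Let $n_0(t,k)$ be the least positive integer such that an S$(t,k,n)$ exists for every admissible $n\ge n_0(t,k)$. The case $t=1$ is trivial.

Wilson~\cite{Wil75} proved that $n_0(2,k)$ is finite, and Keevash~\cite{Kee14} proved the same for all $t$. Other proofs were found by Glock, K\"uhn, Lo, and Osthus~\cite{GKLO} and by Delcourt and Postle~\cite{DePo}. A later proof of Keevash~\cite{Kee24} gives the bound
$$
\log n_0(t,k)=O\Big((2k)^{t+1}\tbinom kt^2\log k\Big).
$$
He asked~\cite[Section 10]{Kee24} whether the right-hand side can be replaced by $O\big(\binom kt\big)$.

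For $k=t+1$ this would mean that $\log n_0=O(t)$. Recently, Cui, Feng, Liu, Xu, Yu, and Zhao~\cite{Cui} gave a deterministic construction of an S$(t,t+1,n)$, $t\ge4$, for the admissible orders $n=3^{3\ell}-h$ with $\ell\ge 3t+5$ and $0\le h\le \mathrm{lcm}(1,\ldots,t+1)-t$. This yields systems of exponential order. Since these orders are sparse, it does not bound the threshold.

Our goal is to answer Keevash's question for all $t$ and $k$.

\begin{theorem}
\label{thm:main}
Let $k>t\ge2$ and $d=k-t$. With absolute implied constants,
$$
\log n_0(t,k)=\begin{cases}
O(t)&\text{if } d=1,\\
O(t\log t)&\text{if } d=2,\\
O\big(\min(t,d)\,d\,t^{3/2}k^{1/2}\log^3k\big)&\text{if } d\ge3.
\end{cases}
$$
\end{theorem}

\begin{corollary}
\label{cor:main}
For all $k>t\ge1$ we have $\log n_0(t,k)=O\big(\binom kt\big)$ and $\log n_0(t,k)=O(k^4\log^3k)$.
\end{corollary}

The construction cuts almost all the $t$-subsets into small disjoint pieces, called rows, each of which has a flexible algebraic decomposition. There is no need for trades between different rows. What prevents the rows from being decomposed separately is an element of a relatively small finite group, and we cancel it by a subset sum. The use of an algebraic template, of clique exchanges, and of the length of a chain of subgroups is due to Keevash~\cite{Kee14,Kee24}. Trades in characteristic three and cones modulo an integer are taken from~\cite{Cui}. Exceptional $t$-subsets are covered link by link, as in~\cite{GKLO}.

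The paper has the following structure. Section~\ref{sec:pre} contains the notation and the basic tools. In Section~\ref{sec:outer} we construct small H-designs and packings. In Section~\ref{sec:cell} we decompose nearly complete $k$-partite hypergraphs. These ingredients are combined in Section~\ref{sec:row} to decompose one row. In Section~\ref{sec:main} the rows are assembled and Theorem~\ref{thm:main} is proved. Some open problems are given in Section~\ref{sec:end}.

\section{Preliminaries}
\label{sec:pre}

In this section we fix the notation, and then discuss divisibility, trades, generation of finite groups, and random choices.

\subsection{Notation}

From now on the parameters of Theorem~\ref{thm:main} are denoted by $t_0$ and $k_0=t_0+d$. The letter $t$ stands for any integer with $1\le t\le t_0$, and $k=t+d$. Logarithms are to base 2, and $n\ge2^{k_0}$ is large. Put
$$
W=3^{k_0}\log n\ \text{ if } d=1,\qquad W=k_0^{dt_0}\log n\ \text{ if } d\ge2 .
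$$
We write $x\lesssim y$ if $x\le W^Cy$ for an absolute constant $C$. Let
$$
\rho=W^{-C_0},\qquad \varepsilon=\rho^2,
$$
where $C_0$ is a sufficiently large absolute constant. The exponents hidden in $\lesssim$ never depend on $C_0$, so any quantity which is $\lesssim\rho$ is as small as we need. Let $w$ be the least common multiple of $\binom{d+j}{j}$, $1\le j\le t_0$. It divides $k_0!/d!$, and for $d=1$ it equals $\mathrm{lcm}(1,\ldots,k_0)=2^{O(k_0)}$. Hence $w\lesssim1$. Also $2^{k_0}\lesssim1$.

\subsection{Partite Sets and Divisibility}

Consider at most $n$ points which are divided into \emph{parts}. A set is \emph{transversal} if it has at most one point in each part. A \emph{face} is a transversal $t$-set and a \emph{block} is a transversal $k$-set. Vectors on faces or blocks have integer entries, and sets are identified with their characteristic vectors. The \emph{boundary} $\partial C$ of a block $C$ is the sum of its faces, and $\partial$ is extended linearly. A vector $F$ on faces is \emph{divisible} if the \emph{degree} $\sum_{e\supseteq I}F(e)$ of every $i$-set $I$, $i\le t$, is a multiple of $\binom{k-i}{t-i}$. Every boundary is divisible.

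\begin{lemma}
\label{lem:wilson}
(a) If there are at least $k+t$ parts, then every divisible vector is a boundary.

(b) If a face $e$ lies in a transversal $(k+t)$-set, then $we=\partial D$ for a vector $D$ on the blocks inside this set, whose entries have absolute value $\lesssim1$.
\end{lemma}
\begin{proof}
For parts of size one, (a) is Wilson's theorem~\cite{Wil90}. In general, choose a point $z_h$ in each part $h$, regard sets as monomials, and write every other point $v$ of part $h(v)$ as $z_{h(v)}+(v-z_{h(v)})$. Then $F=\sum_AF_A\prod_{v\in A}(v-z_{h(v)})$, where $F_A$ is a vector on the $(t-|A|)$-sets of chosen points in the parts missed by $A$. The degrees of $F_A$ are sums of degrees of $F$, so $F_A$ is divisible for the parameters $(t-|A|,k-|A|)$. Hence $F_A=\partial D_A$. Deletions from a factor $v-z_{h(v)}$ cancel, and therefore $F$ is the boundary of $\sum_AD_A\prod_{v\in A}(v-z_{h(v)})$.

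In (b), the vector $we$ is divisible, so $D$ exists by (a). On $k+t$ points $\partial$ is a square matrix, so it is invertible over the rationals. The local decoding lemma in~\cite{Kee24} gives a preimage of $t!\binom kt e$ with entries of absolute value at most $2^kt!$. Hence those of $D$ are at most $2^kw$.
\end{proof}

Suppose that the parts are subdivided into \emph{classes} of a common size $g$. The \emph{type} of a transversal set is the set of classes which it meets. A \emph{line} consists of the $g$ sets $S\cup\{v\}$, where $S$ is transversal and $v$ runs over a class in a part missed by $S$. For a vector $F$ on transversal sets, $\|F\|$ is the largest sum of $|F|$ on a line, divided by $g$. If $D$ is a combination of blocks whose boundary is of interest, we write $\|D\|_\partial=\|\partial|D|\,\|$. We shall often use the following observation. If one point of a random set is uniform in its class, given this class and the other points, then the set belongs to a family $J$ with probability at most $\|J\|$.

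Let $Z$ be a vector on the faces of one type, and let $Y$ be a set of $d$ points which completes them to blocks. The \emph{cone} $\sum_eZ(e)(e\cup Y)$ has boundary $Z$ if all the line sums of $Z$ vanish. The same holds modulo $w$.

Finally, $\cO$ always denotes a family of forbidden transversal sets, each with more than $t$ points. A block is \emph{clean} if it contains no member of $\cO$.

\subsection{Orthogonal Arrays and Trades}
\label{sec:trades}

For $d\ge2$, let $K$ be the smallest field of characteristic three with at least $k_0$ elements. For $r\in\{t-1,t\}$, let $\cC_r\subseteq K^k$ be the set of evaluations, at $k$ fixed distinct elements, of the polynomials of degree less than $r$. Let $\cC_r^*$ be its coset given by the monic polynomials of degree $r$. For $d=1$, let $K=\F_3$, and let $\cC_t$ and $\cC_t^*$ consist of the words with sum $0$ and $-1$, respectively. In all cases $|K|^{k}\lesssim1$ and $|K|^{(d+1)t}\lesssim1$.

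For a $K$-space $U$, let $\cC_r(U)\subseteq U^k$ be the set of sums $\sum_lc_l\eta_l$ with $c_l\in\cC_r$ and $\eta_l\in U$. Each translate of $\cC_r(U)$ in $U^k$ is an \emph{orthogonal array} of strength $r$, i.e., any $r$ coordinates take each value in $U^r$ exactly once. For the use of such translates in inflating a design see, e.g.,~\cite{EtZh}.

Let $C$ be a block. Name its points $(i,0)$, $1\le i\le k$, and call them \emph{roots}. Introduce \emph{fresh} points $(i,a)$ for $a\in K\setminus\{0\}$, so that each word of $K^k$ names a block. The \emph{$r$-splitting} of $C$ is the sum of the words of $\cC_r^*$ minus the sum of the nonzero words of $\cC_r$. It has the same degree as $C$ on every $r$-set. Each of its blocks has at most $r$ roots, and any two of them share at most $r$ points. In the $t$-splitting, each face $e$ of $C$ lies in exactly one block, the \emph{near block} at $e$.

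Let $N$ and $N'$ be blocks which meet in a face $e$. Take a $t$-splitting of $N$ whose near block at $e$ is $N'$, and delete $N'$ from it. The result has boundary $\partial N-\partial N'$, and none of its blocks contains $e$. We call it the \emph{elimination} of $N-N'$. Fresh points are formal at first, and are later given independent random values.

\subsection{Generation of Finite Groups}

Part (b) of the next lemma is the character argument of Alon, Linial, and Meshulam~\cite{ALM}.

\begin{lemma}
\label{lem:group}
Let $\Gamma$ be an abelian group with $w\Gamma=0$ and $|\Gamma|\le2^N$, where $N\ge2$.

(a) Let $(a_C)$ be a finite generating family which is permuted transitively by a group acting on $\Gamma$ by automorphisms. For a subgroup $H$, put $\gamma_H(C)=\log[H+\langle a_C\rangle:H]$. Then the mean of $\gamma_H$ is at least $\log[\Gamma:H]/N$. Consequently, $O(N\log N)$ random members generate $\Gamma$ with probability at least $0.9$.

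(b) Let $A_1,\ldots,A_\ell$ be generating lists of length at most $L$, where $\ell\ge w^2\ln(2wL)$. Then every element of $\Gamma$ is the sum of a sublist of their concatenation.
\end{lemma}
\begin{proof}
A minimal generating subfamily has at most $N$ members. The values of $\gamma_H$ on any of its images add up to at least $\log[\Gamma:H]$, and averaging gives the first claim. Thus each random member multiplies the expected logarithm of the index by at most $1-1/N$.

For (b), keep each term with probability $1/2$. The Fourier coefficient of the sum at a character $\chi$ is $\prod_i\prod_{a\in A_i}(1+\chi(a))/2$. A character is determined by its values on $A_i$, and $|1+\chi(a)|/2\le e^{-1/w^2}$ if $\chi(a)\ne1$. By the inequality of means, the absolute values of the nontrivial coefficients add up to at most
$$
\frac1\ell\sum_i\sum_{\chi\ne1}\prod_{a\in A_i}\Big|\frac{1+\chi(a)}2\Big|^\ell\le(1+we^{-\ell/w^2})^L-1<1 .
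$$
Hence every element has positive probability.
\end{proof}

\subsection{Random Choices}

We use the Chernoff bound in the following form. Suppose that $0\le X_i\le b$ and that the expectations of the $X_i$, each conditioned on the past, always add up to at most $m$. Then $\sum X_i>6m+bx$ has probability at most $2^{-x}$. Hence $n^{O(k_0)}$ such sums are all $\lesssim m+b$ with probability at least $0.99$.

\begin{lemma}
\label{lem:choice}
Suppose that each of finitely many tasks has a random outcome, which occupies $\lesssim1$ out of $n^{O(k_0)}$ items. Suppose that the \emph{load} of each item, i.e., the expected number of tasks which occupy it, is $\lesssim\rho$. Then outcomes can be chosen so that no item is occupied by two tasks. Moreover, given $n^{O(k_0)}$ sums to which each outcome contributes a nonnegative amount $\lesssim1$, we can keep each sum $\lesssim1+m$, where $m$ is its expectation.
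\end{lemma}
\begin{proof}
Let $L\lesssim1$ bound the number of items of an outcome. Draw $2Lx$ independent candidates for each task, where $x=O(k_0\log n)$ is large enough. By the Chernoff bound we may assume that each item is occupied by at most $x$ candidates, and that the bounds on the sums hold for all the candidates together. Each candidate conflicts with at most $Lx$ others. By Haxell's theorem~\cite{Hax}, a graph with maximum degree $\Delta$ whose vertices are partitioned into sets of size at least $2\Delta$ has an independent transversal.
\end{proof}

Conditioning each outcome on an event of probability at least $1/2$ at most doubles the loads and the expectations. This will be used without comment.

\section{The Outer Designs}
\label{sec:outer}

In this section we construct the small designs which will be inflated by orthogonal arrays. Section~\ref{sec:H} gives exact designs for $d\ge3$. For $d\le2$ they are too large for our purpose, and Section~\ref{sec:pack} gives nearly perfect packings instead.

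\subsection{Rows and H-designs}
\label{sec:H}

An \emph{H-design} H$(m,s,k,t)$ is a set of blocks, on $m$ parts of size $s$, which covers each face exactly once.

\begin{lemma}
\label{lem:rows}
Consider $p$ parts of size $M$ and a prime $q\ge\max(p,M)$. There is a random family of $q^t$ transversal sets, called \emph{rows}, such that each transversal $t$-set lies in exactly one row. The size of each row is binomial with parameters $p$ and $M/q$. A given transversal $(t+a)$-set lies in a row with probability $q^{-a}$.
\end{lemma}
\begin{proof}
Label the parts by distinct elements $h\in\F_q$, and map each part into $\F_q$ by an independent random injection $x$. For each polynomial $P$ of degree less than $t$, take the elements with $x=P(h)$.
\end{proof}

For large $p$ we always take $q$ in $[p,p+p^{0.6}]$, which is possible by~\cite{BHP}. In the next lemma a linear function of a face decides which block covers it, as in the block spreading of Wilson and Blanchard~\cite{Bla}. The point is that a trace does this with small parts.

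\begin{lemma}
\label{lem:H}
Let $M=\lceil(\log n)^{10}\rceil$. There is an integer $s$, with $\log s=O(t_0^{3/2}k_0^{1/2}\log^3M)$, such that an H$(m,s,k,t)$ exists for all $t\le t_0$ and $M/2\le m\le2M$.
\end{lemma}
\begin{proof}
Let $e=\lceil C\sqrt{k_0t_0}\log M\rceil$, where $C$ is a large constant. Apply Lemma~\ref{lem:rows} to $m$ parts of size $k_0+e$. The mean size of a row is within 1 of $k_0+e$. It deviates by more than $e-1$ with probability at most $2\exp(-(e-1)^2/(3k_0+3e))<q^{-t}$. So we may assume that all the row sizes are in $[k_0,k_0+2e]$.

Let $N=(k_0+2e)!/d!$ and $\cR=\Z_N[X]/(f)$, where $f$ is monic of degree $\lceil\log(k_0+2e)\rceil$ and irreducible modulo each prime divisor of $N$. The elements with coefficients $0$ and $1$ have invertible differences. Replace each point by a copy of $\cR^{t_0}$. Then $s=(k_0+e)|\cR|^{t_0}$ has the required size, and it remains to put an H-design on each row.

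Number the copies in a row by $1,\ldots,m'$. Choose $h_i\in\cR$ with invertible differences, and let $\nu_i=(1,h_i,\ldots,h_i^{t-1})\in\cR^t\subseteq\cR^{t_0}$. Put $N'=(m'-t)!/d!$, a divisor of $N$. For a $t_0\times t$ matrix $A$ over $\cR$, let $\mathrm{tr}\,A\in\Z_{N'}$ be the constant coefficient of the sum of its diagonal entries.

Let ${\bf j}=(j_1,\ldots,j_{m'-k})$ be a sequence of distinct indices, and let $B$ be the set of the other $k$ indices. For a $t$-set $T\subset B$, list lexicographically the $N'$ such sequences which avoid $T$. The position of ${\bf j}$, counted from zero, is
$$
\sum_l\frac{(m'-t-l)!}{d!}\,\big|\{i<j_l~:~i\notin T\cup\{j_1,\ldots,j_{l-1}\}\}\big|=\gamma_0+\sum_{i\in T}\gamma_i,
$$
where the integers $\gamma_i$ depend only on ${\bf j}$. For each ${\bf j}$, and each $A$ with $\mathrm{tr}\,A=\gamma_0$, take the block
$$
\{(i,A\nu_i+\gamma_i\nu_i)~:~i\in B\}.
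$$
A face $\{(i,x_i):i\in T\}$ determines a unique matrix $A'$ with $A'\nu_i=x_i$ for $i\in T$. For a given ${\bf j}$ avoiding $T$, the only possible $A$ has trace $\mathrm{tr}\,A'-\sum_{i\in T}\gamma_i$. Thus the face is covered exactly once, by the sequence ${\bf j}$ whose position is $\mathrm{tr}\,A'$.
\end{proof}

\subsection{The Outer Packing}
\label{sec:pack}

For $d\ge3$, let $M$ and $s$ be as in Lemma~\ref{lem:H}, and let $I=[M/2,2M]$. For $d\le2$, let $Q\in[\varepsilon^{-3},3\varepsilon^{-3}]$ be a power of 3 if $d=1$ and a power of 2 if $d=2$. In these two cases put $s=Q^{d-1}$, $M=\lfloor(1-\varepsilon/2)Q\rfloor$, and $I=[(1-\varepsilon)Q,Q]$.

\begin{lemma}
\label{lem:outer}
Let $\Omega$ consist of $m\in I$ parts of size $s$. There are a family $\cD$ of transversal $k$-sets which covers each $t$-set at most once, and a family of \emph{allowed} transversal $k$-sets, with the following properties. Here $G$ denotes the family of $t$-sets covered by $\cD$.
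\begin{enumerate}
\item[(1)] All the $t$-subsets of an allowed set are in $G$. If $d\ge3$, then every transversal $k$-set is allowed.
\item[(2)] Let $d\le2$, and let $A$ be a transversal set with $|A|<t$ or $A\in G$. If $k-|A|$ independent uniform elements are added to $A$, then the result fails to be allowed with probability $\lesssim\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $d\ge3$ use Lemma~\ref{lem:H}. For $d\le2$, label the parts by distinct elements of $\F_Q$. At most $\varepsilon Q$ labels are unused. Let $\sigma(A)$ be the sum of the labels of $A$.

For $d=1$, let $\cD$ consist of the $k$-sets with sum zero~\cite{GrSl}. A $t$-set $T$ is in $G$ if and only if $-\sigma(T)$ is a used label outside $T$. Hence each $(t-1)$-set lies in at most $\varepsilon Q+t$ sets outside $G$. Call $B$ allowed if $\sigma=\sigma(B)\ne0$ and the triples $h+\F_3\sigma$, $h\in B$, are pairwise disjoint and consist of used labels. Then (1) holds. Let $B=T\cup\{x\}$ with $T\in G$. The conditions that $x-\sigma=-\sigma(T)$ is used and is not in $T$ hold already. Each other condition excludes at most $\varepsilon Q$ values of $x$. This proves (2).

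For $d=2$, write the elements as pairs $(h,x)$, where $h$ is a used label and $x\in\F_Q$. Fix $\beta_0\in\F_Q$ of absolute trace one, and let $e_2$ denote the second elementary symmetric function. For each $k$-set $B$ of used labels with sum zero, each $\beta\in\{0,\beta_0\}$, and each polynomial $P=\beta z^t+e_2(B)z^{t-1}+\cdots$, put $\{(h,P(h^2)):h\in B\}$ in $\cD$.

Consider a $t$-set with label set $T$, and write $\sigma=\sigma(T)$. Let $f$ be the coefficient of $z^{t-1}$ in the polynomial of degree less than $t$ which interpolates its values at the nodes $h^2$. Given $B\supset T$ and $\beta$, it lies in one corresponding member of $\cD$ if $f=e_2(B)+\beta\sigma^2$, and in none otherwise. Hence the two elements of $B\setminus T$ must be the roots of
$$
z^2+\sigma z+f+e_2(T)+(1+\beta)\sigma^2 .
$$
For $\sigma=0$ there are no distinct roots. For $\sigma\ne0$ there are two roots for exactly one $\beta$. So the $t$-set is covered at most once, and it is covered unless $\sigma=0$ or a root is unused or in $T$. Now fix $t-1$ of its elements. At most one label of the last element gives $\sigma=0$. For any other label, $f$ is a bijective function of the last value $x$, and at most $2(\varepsilon Q+t)$ values of $f$ are excluded. Call a $k$-set allowed if all its $t$-subsets are in $G$. Then (2) follows from a union bound.
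\end{proof}

We can now fix the remaining parameters. Let $\tau=\min(t_0,d+1)$. Let $R$ be the least power of 3 with $R\ge(2Ms)^d/\varepsilon$, and let $g$ be the least power of $|K|$ with $g\ge R^{\tau+1}$. Let $V$ be a $K$-space with $g$ elements. We assume from now on that
\begin{equation}
\label{eq:size}
b:=Msg\le n^{1/100}.
\end{equation}

\section{The Cell Construction}
\label{sec:cell}

In this section there are $k$ parts, each of which is a single class of size $g$. Such a partite set is called a \emph{cell}. We turn a sparse signed decomposition of a set of faces into a true decomposition of its complement.

\begin{lemma}
\label{lem:cell}
Let $J=\partial D$ be a set of faces of a cell, where $\|D\|_\partial\lesssim\rho$, and let $\|\cO\|\lesssim\rho$. Then the faces outside $J$ can be partitioned into clean blocks.
\end{lemma}
\begin{proof}
{\bf The template.} Identify each part with $V$ by an independent random bijection. Consider the $g$ blocks $y+c\eta$, $\eta\in V$, where $y\in V^k$ and $c\in K^k$. Let $A$ be a set of coordinates which contains some $i$ with $c_i\ne0$. Condition on all the bijections except the $i$th. For each $\eta$, at most $a\lesssim\rho g$ points in coordinate $i$ would put the restriction of the block to $A$ in $J\cup\cO$. This happens for at least $x$ values of $\eta$ with probability at most $a^x/x!$. So we can fix the bijections in such a way that, for all such $y$, $c$, and $A$,
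\begin{equation}
\label{eq:lines}
\big|\{\eta\in V~:~(y+c\eta)|_A\in J\cup\cO\}\big|\lesssim\rho g .
\end{equation}

The \emph{template} $\cT=\cC_t(V)$ partitions the faces. Let $\cT_0$ be the set of its blocks which contain a member of $J\cup\cO$. The template blocks through $t-1$ given points have the form $y+c\eta$, where $c$ has only $t-1$ zeros. Hence $\|\cT_0\|_\partial\lesssim\rho$ by (\ref{eq:lines}). The faces outside $J$ which are not covered by $\cT\setminus\cT_0$ form the set $L=\partial(\cT_0-D)$.

\noindent{\bf General position.} Attach to a point $x$ of part $i$ the vector $(\nu_i,x)\in K^t\oplus V$, where $\nu_i$ is the $i$th column of a generator matrix of $\cC_t$. Call a set of points \emph{independent} if these vectors are independent over $K$. Every face is independent.

Replace each signed copy of a block in $\cT_0-D$ by a $t$-splitting whose fresh points are uniform in their parts. Condition on the points being distinct and the blocks being independent. Take the $(t+1)$-subsets of the new blocks as items. Each item has a fresh point, and $i\le t$ given points lie in $\lesssim\rho g^{t+1-i}$ copies, so the loads are $\lesssim\rho$. By Lemma~\ref{lem:choice} we get $L=\partial D'$, where $\|D'\|_\partial\lesssim\rho$ and $D'$ is a signed family of independent blocks, any two of which share at most $t$ points.

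\noindent{\bf The exchange.} Replace each block of $D'$ by a formal $t$-splitting with its own fresh points. At each face $e$, pair the near blocks of opposite signs. This leaves one positive near block if $e\in L$, and none otherwise. Replace each pair by a formal elimination. Two blocks of $D'$ are paired at most once, so different eliminations have no new face in common. Hence every formal face with a fresh point which occurs lies in exactly one positive and one negative block.

We obtain formal families ${\cal P}$ and ${\cal N}$ with $\partial{\cal P}-\partial{\cal N}=L$. Call the points of the blocks of $D'$ roots. The families have the following properties.
\begin{itemize}
\item A positive block has at most $t$ roots, and a negative block has at most $t-1$.
\item Two negative blocks share at most $t-1$ formal points.
\item Each fresh point lies in $\lesssim1$ blocks, and all the roots of these blocks lie in one block of $D'$.
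\end{itemize}
Give the fresh points independent uniform values in their parts. Any $i<t$ points are the roots of $\lesssim\rho g^{t-i}$ negative blocks. Hence the expected number of negative blocks which are equal to a given block is $\lesssim\rho g^{-d}$.

\noindent{\bf The switch.} For $N\in{\cal N}$, let $N^0\in\cT$ agree with $N$ in the first $t$ coordinates. Let $\eta_1,\ldots,\eta_d$ be the other coordinates of $N-N^0$, and let $U$ be their span. The arrays $N^0+\cC_t(U)\subseteq\cT$ and $N+\cC_t(U)$ cover the same faces. Their blocks are $N^0+\sum c_l\eta_l$ and $N+\sum c_l\eta_l$ with $c_l\in\cC_t$. These are $\lesssim1$ linear functions of $N$, given by matrices over $K$. Those of the first kind are projections onto the code, and those of the second kind are invertible. We avoid three kinds of events.
\begin{enumerate}
\item \emph{A positive block is not clean, or a block of one of these arrays contains a member of $J\cup\cO$.} Each such event has probability $\lesssim\rho$. For positive blocks this is clear. The restriction of one of the linear functions to any $t$ coordinates has rank $t$, and $N$ has at least $d+1$ fresh points. So the restriction depends on one of them, and (\ref{eq:lines}) applies.

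\item \emph{The template arrays of $N$ and $N'$ intersect, where $N$ and $N'$ share a fresh point.} Their roots are independent, so $N\cup N'$ is independent except with probability $\lesssim1/g$. In that case the spans of $N$ and $N'$ meet in dimension less than $t$. A common template block would lie in both spans, because the projections fix the code. This is impossible, as a block spans at least $t$ dimensions.

\item \emph{The same, where $N$ and $N'$ share no fresh point.} Each projection is $g^d$-to-one. So a given template block lies in an expected number $\lesssim\rho$ of the arrays. Thus, for a fixed $N$, these probabilities add up to $\lesssim\rho$.
\end{enumerate}
Each event depends on at most $2k$ fresh points, and the events which depend on a given fresh point have total probability $\lesssim\rho$. By the Lov\'asz local lemma they can all be avoided.

In $\cT\setminus\cT_0$, replace $N^0+\cC_t(U)$ by $N+\cC_t(U)$ for every $N\in{\cal N}$. The new packing covers the same faces and contains ${\cal N}$. Replacing ${\cal N}$ by ${\cal P}$ completes the proof.
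\end{proof}

\section{The Row Construction}
\label{sec:row}

Let $\Omega$, $\cD$, and $G$ be as in Lemma~\ref{lem:outer}. Replace each element of $\Omega$ by a class of $g$ points, identified with $V$. This gives $m$ parts of size $sg$. The result of this section is the following.

\begin{theorem}
\label{thm:row}
Let $m\in I$, and let $J$ be a set of faces whose complement is divisible. If $\|J\|,\|\cO\|\le\varepsilon$, then the complement of $J$ can be partitioned into clean blocks.
\end{theorem}

Call a face \emph{regular} if its type is in $G$, and call a block \emph{allowed} if its type is allowed. Each member of $\cD$ defines a cell, and these cells partition the regular faces. We write $F\approx F'$ if $F-F'=\partial D$, where $D$ is supported on the blocks of the cells and $\|D\|_\partial\lesssim\rho$. To apply Lemma~\ref{lem:cell}, we have to enlarge $J$ by a few blocks until its regular part is $\approx0$. A signed version of these blocks is found in Section~\ref{sec:signed}, and it is made positive in Section~\ref{sec:positive}.

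\subsection{Sparse Signed Decompositions}
\label{sec:signed}

Let $\lambda$ be the number of transversal $k$-subsets of $\Omega$ through a transversal $t$-set. Note that $\lambda/\varepsilon\le R$. By Lemma~\ref{lem:outer}, for a member of $G$ all but $\lesssim\varepsilon\lambda$ of them are allowed. For a vector $D$ on blocks, let $\Delta(D)$ be the largest sum of $|D|$ over the blocks of one type through $t-1$ given points. Clearly $\|D\|_\partial\le\lambda\Delta(D)/g$.

\begin{lemma}
\label{lem:signed}
Let $F$ be a divisible vector on regular faces with $\|F\|\lesssim\varepsilon$. Then $F=\partial D$ for a vector $D$ on allowed blocks with $\Delta(D)\lesssim\varepsilon g/\lambda$.
\end{lemma}
\begin{proof}
First we show that $F$ is in the lattice $\Lambda$ generated by the boundaries of allowed blocks. For $d\ge3$ this is Lemma~\ref{lem:wilson}. Let $d\le2$, and draw fresh points from the whole point set. For an irregular face $e$, take two random completions $N$ and $N'$ of $e$ and a random elimination of $N-N'$. By Lemma~\ref{lem:outer}, all the blocks of the elimination are allowed, except with probability $\lesssim\varepsilon$. Fix a block $N'=N_e$ for which the conditional probability is also $\lesssim\varepsilon$.

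For any block $C$, take a random $t$-splitting. For each irregular $e\subset C$, eliminate the near block at $e$ against $N_e$. With positive probability all the remaining blocks are allowed, so $\partial C-\sum_{e}\partial N_e\in\Lambda$, where $e$ runs over the irregular faces of $C$. Since $F$ is a boundary which vanishes on irregular faces, it follows that $F\in\Lambda$.

Divide each class into subclasses of size $R$. Let $\pi$ map a vector on faces to the list of its sums, modulo $w$, on the lines defined by the subclasses. For an allowed type, the elements $\pi\partial C$, with $C$ of this type, generate a group whose order has logarithm $\lesssim g^t/R$. The permutations of the classes which respect the subclasses are transitive on these blocks. By Lemma~\ref{lem:group}(a) and the Chernoff bound, the group is generated by blocks of which $\lesssim g/R$ pass through any $t-1$ points. Since $F\in\Lambda$, there is a combination $D_1$ of these generators, with coefficients in $[0,w)$, such that $\pi(F-\partial D_1)=0$. We have $\Delta(D_1)\lesssim g/R\le\varepsilon g/\lambda$.

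Reduce the entries of $F-\partial D_1$ to $[0,w)$ and call the result $F_1$, so that $\|F_1\|\lesssim\varepsilon$. The restriction of $F_1$ to a product of $t$ subclasses has line sums zero modulo $w$. For each such product choose a random allowed type which extends its type, and random points in the $d$ new classes. Let $D_2$ be the sum of the resulting cones. Then $\partial D_2\equiv F_1\pmod w$.

Fix an allowed type $B$, a set $S$ of $t-1$ points in distinct classes of $B$, and a face type $T\subset B$ whose classes contain $i$ points of $S$. The cones on faces of type $T$ contribute an expected weight
$$
\lesssim\varepsilon g^{t-i}\cdot\lambda^{-1}g^{-(t-1-i)}=\varepsilon g/\lambda
$$
to the blocks of type $B$ through $S$. Since $t-i\le\tau$, one cone contributes at most $wR^\tau\le w\varepsilon g/\lambda$. By the Chernoff bound we can take $\Delta(D_2)\lesssim\varepsilon g/\lambda$.

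Now $F-\partial D_1-\partial D_2=wF_2$, where $\|F_2\|\lesssim\varepsilon$. Extend each signed copy of a face in $F_2$ to a random transversal $(k+t)$-set, conditioned on all its blocks being allowed, and apply Lemma~\ref{lem:wilson}(b). The condition has probability at least $1/2$ by Lemma~\ref{lem:outer}. The number of types of size $k+t$ through $B$ is $\binom kt/\lambda$ times the number through a face type, and each of them contains $\binom{k+t}t\lesssim1$ face types. So the same computation bounds the expected weights by $\lesssim\varepsilon g/\lambda$, and the Chernoff bound completes the proof.
\end{proof}

\subsection{From Signed Blocks to a Packing}
\label{sec:positive}

\begin{lemma}
\label{lem:positive}
Let $J$ be a divisible set of regular faces with $\|J\|\lesssim\varepsilon$, and let $\|\cO\|\le\varepsilon$. Then there is a family $P$ of clean allowed blocks, with pairwise distinct faces none of which is in $J$, such that $J+\partial P\approx0$.
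\end{lemma}

\begin{proof}[Proof for $d=1$]
Write $J=\partial D$ as in Lemma~\ref{lem:signed}. Let $C$ be an allowed block with labels $h_1,\ldots,h_k$ and sum $\sigma$. Take the $t$-splitting of $C$ in which $(i,a)$ is uniform in the class with label $h_i+a\sigma$. The words with sum $-1$ give blocks of cells. The nonzero words with sum $0$ give a family $P(C)$ of allowed blocks with distinct faces, each with at least two fresh points. Thus $\partial C+\partial P(C)$ is the boundary of a family of blocks of cells.

Each signed copy of a block $C$ in $D$ is a task. For a positive copy put $P(C)$ in $P$. For a negative copy put in $P$ the families $P(C')$, $C'\in P(C)$, each with its own fresh points. The items are the faces of all the blocks used, except for the faces of $C$. Condition on the items being distinct and outside $J$, and on the blocks put in $P$ being clean. This fails with probability $\lesssim\varepsilon$.

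A given face can be an item for at most $3^tQ\lesssim\lambda$ types of $C$, since $\sigma$ and the shifts of its points determine the type. An item has $i<t$ roots, so each type contributes $\lesssim\Delta(D)g^{t-1-i}g^{-(t-i)}$ to its load. Hence the loads are $\lesssim\varepsilon$. Lemma~\ref{lem:choice} gives disjoint items with $\lesssim\varepsilon g$ of them on each line. Every face of the blocks of cells which were used is an item or a face of $D$, and therefore $J+\partial P\approx0$.
\end{proof}

For $d\ge2$ the outer design has no such trades. We use instead arrays of strength $t-1$, which have so few blocks that they can be placed on all the allowed types at once.

\begin{proof}[Proof for $d\ge2$]
Call a vector on the faces of one regular type \emph{null} if its line sums vanish, and \emph{small} if the sum of its absolute values is $\lesssim1$. If $Z_1,Z_2,\ldots$ are small null vectors with $\|\sum|Z_i|\,\|\lesssim\rho$, then
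\begin{equation}
\label{eq:null}
\textstyle\sum Z_i\approx0 .
\end{equation}
Indeed, take a cone on each $Z_i$ with $d$ random points from the other classes of its cell. Apart from the faces of the $Z_i$ themselves, each face receives an expected weight $\lesssim\rho$, and the Chernoff bound applies.

\noindent{\bf The reserve.} Let $\mu$ be the least multiple of $2|K|^t$ which is at least $\rho g/\lambda$. On each allowed type place $\mu$ independent random translates of $\cC_{t-1}(V)$, in \emph{batches} of $2|K|^t$. Since $g\ge R^2$, there are at least $1/\rho$ batches of each type. Let $A$ be the sum of all their blocks. The faces of a translate which have a given type form a \emph{hyperplane} $\sum a_ix_i=v$, with nonzero $a_i\in K$. A hyperplane meets each line of its type once, so $\|A\|_\partial\lesssim\rho$.

The difference of two hyperplanes $\phi=0$ and $\phi'=0$ of the same type is a sum of small null vectors with disjoint supports. To see this, let $x$ lie in exactly one of them, and put $\eta=\phi(x)+\phi'(x)\ne0$. Each hyperplane meets every line of the box $x+(K\eta)^t$ once. Moreover, any other element of this box which lies in exactly one of the hyperplanes defines the same box.

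Let $\lambda_0$ be the least number of allowed types through a member of $G$. On each regular type set aside $\mu\lambda_0$ of the hyperplanes of $\partial A$, and let $F$ be the sum of all the others. Then $\|F\|\lesssim\varepsilon$. Compare the hyperplanes set aside with those of $\mu\lambda_0$ copies of $\cC_{t-1}(V)$ in each cell. By (\ref{eq:null}), $\partial A\approx F$. In particular $F$ is divisible, and Lemma~\ref{lem:signed} gives $J+F=\partial D$ with $\Delta(D)\lesssim\rho\mu$. It suffices to find $P$ with $\partial P\approx\partial(A-D)$.

Call a block of a translate \emph{bad} if it contains a member of $J\cup\cO$ or shares a face with another translate. Let $A_0$ be the sum of the bad blocks. We start from the packing $A-A_0$, and treat each signed copy of a block in $A_0-D$ as a task.

\noindent{\bf One task.} Given $\pm C$, choose a random batch of the type of $C$. Replace $C$ by a $(t-1)$-splitting with fresh points uniform in the classes of $C$. Add to the packing the split blocks which now have a positive sign. To each negative split block $N$ assign its own translate of the batch. Let $N^0$ be the block of this translate which agrees with $N$ in the first $t-1$ coordinates. Let $\eta_1,\ldots,\eta_{d+1}$ be the other coordinates of $N-N^0$, and let $U$ be their span. \emph{Remove} $N^0+\cC_{t-1}(U)$, and \emph{insert} $N+\cC_{t-1}(U)$ without $N$.

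The total change has the same degrees as $\pm C$ on all $(t-1)$-sets. So its boundary differs from $\pm\partial C$ by small null vectors. Call the outcome \emph{good} if no removed block is bad, the split and inserted blocks are clean, and their faces are distinct and lie neither in $J$ nor in any translate.

\noindent{\bf Choice of the reserve.} Fix $\pm C$ and a batch, and regard both the translates and the fresh points as random. Given the other translates, the fresh points of $N$ and $\eta_1,\ldots,\eta_{d+1}$ are independent and uniform. Given also the $\eta_l$, each removed or inserted block is $N$ plus a fixed vector. Any $t$ coordinates of a split block include a fresh one. Hence a split, removed, or inserted block contains a member of $J\cup\cO$, or a face of a translate other than its own, with probability $\lesssim\rho$.

A face of $N$ lies in its own translate with probability $1/g$, and this is the only way for a face of an inserted block to do so. Two formally different faces coincide with probability at most $1/g$, because a nonzero word of $\cC_{t-1}$ has fewer than $t$ zeros. Hence the outcome fails to be good with probability $\lesssim\rho$.

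Order all the batches. For each batch, bound the probability of failure, over the fresh points only, by the sum of two terms in $[0,1]$. The second term counts conflicts with later batches, and the first counts all other failures. The first has expectation $\lesssim\rho$ given the earlier batches, and the second has expectation $\lesssim\rho$ given the later ones. Apply the Chernoff bound in both directions. With probability at least $0.98$, for every allowed $C$ and both signs, the outcome with a random batch is good with probability at least $1/2$.

The block of a random translate through $t-1$ given points has its other points independent and uniform. So the same argument gives $\Delta(A_0)\lesssim\rho\mu$. Fix a reserve with both properties.

\noindent{\bf Choice of the outcomes.} Condition on good outcomes. The items are the faces of the split and inserted blocks, and the removed blocks. Since $\Delta(A_0-D)\lesssim\rho\mu$, the expected number of split blocks equal to a given block is $\lesssim\rho\mu g^{-d-1}$. For a fixed translate and fixed $c_l\in\cC_{t-1}$, the map $N\mapsto N+\sum c_l\eta_l$ is a bijection, and $N\mapsto N^0+\sum c_l\eta_l$ is $g^{d+1}$-to-one. A face lies in $\lambda g^d$ blocks, so its load is $\lesssim\lambda\rho\mu/g\lesssim\rho^2$. A batch is chosen with probability $\lesssim1/\mu$, so the load of a removed block is $\lesssim\rho$.

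By Lemma~\ref{lem:choice} all the changes can be made together, with $\lesssim\rho g$ items on each line. The resulting packing $P$ satisfies $\partial P\approx\partial(A-D)$ by (\ref{eq:null}).
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:row}:}

We first cover the irregular faces outside $J$, which exist only for $d\le2$. By Lemma~\ref{lem:outer}, each $(t-1)$-set lies in $\lesssim\varepsilon v$ irregular faces, where $v=msg$. Add $d$ random points to each face which has to be covered. Condition on obtaining a clean block whose other faces are regular and outside $J$, and take these other faces as items. An item has $i$ roots, where $t-d\le i<t$, so its load is $\lesssim\varepsilon v^{t-i}v^{-(t-i)}=\varepsilon$. Hence Lemma~\ref{lem:choice} applies.

Let $J_1$ be the set of regular faces which are in $J$ or in the chosen blocks. Then $\|J_1\|\lesssim\varepsilon$. The set of uncovered faces is divisible. So is the set of all regular faces, since every cell has a template. Therefore $J_1$ is divisible. Add the blocks $P$ given by Lemma~\ref{lem:positive}. Since $J_1+\partial P\approx0$ and different cells have no common face, Lemma~\ref{lem:cell} decomposes what remains of each cell.
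\hfill$\Box$

\section{S$(t,k,n)$ for All Admissible Orders}
\label{sec:main}

In this section we divide the $n$ points into \emph{columns} of size $b=Msg$ and a set $E$ of fewer than $b$ points. Each column is divided into $M$ \emph{sites} of size $sg$. In Section~\ref{sec:columns} we decompose the sets which are transversal to the columns. In Section~\ref{sec:cores} the other sets are reduced to this case.

\subsection{Transversal Sets}
\label{sec:columns}

Take $p$ columns, omitting at most $t_0$ of them, so that $p\ge n^{0.98}$ by (\ref{eq:size}). In this subsection the parts are the columns and the classes are the sites.

\begin{theorem}
\label{thm:columns}
Let $J$ be a set of faces whose complement $F$ is divisible. Suppose that $J\cup\cO$ has $\lesssim1$ members on each line. Then there is a random partition of $F$ into clean blocks in which, for $1\le a\le d$, any given $(t+a)$-set lies in a block with probability at most $n^{-0.9a}$.
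\end{theorem}
\begin{proof}
Let $\pi$ map a vector on faces to the list of its line sums modulo $w$. Let $\Gamma$ be generated by the elements $\pi\partial C$, where $C$ is a block. By Lemma~\ref{lem:wilson}, $\pi F\in\Gamma$. If $f$ is the number of faces, then $\log|\Gamma|\le N$ for some $N\lesssim f/(sg)$. The permutations which respect the columns and the sites are transitive on blocks, so Lemma~\ref{lem:group}(a) applies.

Draw uniform random blocks one after another. Call a block \emph{available} if it is clean and none of its faces is in $J$ or in a block drawn before. A drawn block is kept if it is available. We shall draw $\lesssim N$ blocks in all. Hence, with probability at least $0.99$, they have $\lesssim1$ faces on each line. We claim that as long as this bound holds, every subgroup $H$ satisfies
\begin{equation}
\label{eq:gain}
\log[\Gamma:H]/N\lesssim\mathbb{E}\big[\gamma_H(C)\,1_{C\text{ is available}}\big],
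\end{equation}
where $C$ is a uniform block.

To prove it, take a $t$-splitting of $C$ with fresh points from the whole point set. For each near block $e\cup Y$, choose for each point of $e$ a uniform partner in its site. Replace $e\cup Y$ by the alternating sum of the $2^t-1$ blocks obtained by exchanging a nonempty subset of $e$ for its partners. This changes the vector by a cone on a vector with zero line sums, so $\pi\partial$ is preserved. Thus $\pi\partial C$ is a signed sum of $\lesssim1$ terms $\pi\partial C'$, in which every $t$ points of $C'$ include a random one. For each $C$, with probability at least $1/2$ all the $C'$ are available blocks, and then $\gamma_H(C)\le\sum\gamma_H(C')$. By symmetry, when $C$ is uniform and randomly ordered, each $C'$ is equally likely to be any given block. Now (\ref{eq:gain}) follows from Lemma~\ref{lem:group}(a).

Use $\ell=\lceil w^2\ln(2wn^k)\rceil$ phases. By (\ref{eq:gain}), $\lesssim N$ draws in each phase ensure that, with probability at least $0.9$, the bound on the lines holds and the blocks kept in every phase generate $\Gamma$. Condition on this event. By Lemma~\ref{lem:group}(b), some family $P$ of kept blocks satisfies $\pi(F-\partial P)=0$.

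Apply Lemma~\ref{lem:rows} to the $p$ columns, with the sites as elements. By the usual tail bound for the binomial distribution, all the rows have sizes in $I$ with probability at least $1/2$. Condition on this event too. Each face lies in the union of the sites of exactly one row. In the restriction of $F-\partial P$ to a row, the degree of a set with fewer than $t$ points is a sum of line sums, and hence a multiple of $w$. So this restriction is divisible. Its missing faces and forbidden sets have $\lesssim1$ members on each line, which is less than $\varepsilon g$. By Theorem~\ref{thm:row}, with the sites of the row as parts, it can be partitioned into clean blocks.

Finally, a given transversal $(t+a)$-set lies in a row with probability at most $2p^{-a}$. There are at least $f(n/2k)^a$ such sets and $\lesssim f$ draws, so it lies in a drawn block with probability $\lesssim(2k/n)^a$. The sum is at most $n^{-0.9a}$.
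\end{proof}

\subsection{The Remaining Sets}
\label{sec:cores}

\noindent{\bf Proof of Theorem~\ref{thm:main}:}

We first verify (\ref{eq:size}). By the choice of the parameters,
$$
\log b=O\big(\tau(d\log(Ms)+\log W)\big).
$$
This is $O(t_0+\log\log n)$ for $d=1$, and $O(t_0\log t_0+\log\log n)$ for $d=2$. For $d\ge3$ it is $O(\tau dt_0^{3/2}k_0^{1/2}(\log\log n)^3)$. Hence (\ref{eq:size}) and $n\ge2^{k_0}$ hold whenever $\log n$ is at least a large constant times the bound in the theorem. Let such an $n$ be admissible.

The \emph{core} of a $t_0$-set consists of its points which lie in $E$ or share a column with another of its points. We process the possible cores $S$ in order of decreasing size. Put $t=t_0-|S|$. The $t_0$-sets with core $S$ are the sets $S\cup e$, where $e$ is a transversal $t$-set in the columns missed by $S$. Those which are still uncovered will be covered by blocks $S\cup C$, where $C$ is a transversal $(t+d)$-set in the same columns. The $t_0$-subsets of such a block which do not contain $S$ are called \emph{spilled}. Their cores are smaller than $S$. We stop if some $(t_0-1)$-set forms a spilled set with more than $10k_0^2\log n$ points of one site.

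Suppose that we reach $S$ without stopping. All the $t_0$-sets with larger cores are covered, so every uncovered $t_0$-set which contains $S$ has core $S$. The uncovered sets satisfy the divisibility conditions for $(t_0,k_0)$. Hence the sets $e$ for which $S\cup e$ is uncovered form a divisible vector for $(t,t+d)$. Let $J$ consist of the transversal sets $e$ for which $S\cup e$ is spilled. Let $\cO$ consist of the transversal sets which form a spilled set with a proper subset of $S$. Then $J\cup\cO$ has $\lesssim1$ members on each line.

If $t\ge1$, we take the blocks $C$ from Theorem~\ref{thm:columns}. If $t=0$ and $S$ is uncovered, we take a uniform clean transversal $d$-set, which satisfies the same probability bound. The blocks $C$ are clean and any two of them share fewer than $t$ points, so no $t_0$-set is covered twice.

It remains to show that we need not stop. Fix a $t_0$-set $X$ and count the cores $S$ with $|S\setminus X|=a$. Each point of $S\setminus X$ lies in $E$ or shares its column with another point of $S$. So these points meet at most $a/2$ columns which are missed by $X$, and there are at most $2^{t_0}(4k_0b\sqrt n)^a$ such cores. The step for $S$ spills $X$ only if $1\le a\le d$ and the $(t+a)$-set $X\setminus S$ lies in a block $C$. Given the past, this has probability at most $n^{-0.9a}$. Thus, for a fixed $(t_0-1)$-set $X_0$ and a fixed site, the conditional expectations of the numbers of newly spilled sets $X_0\cup\{v\}$, with $v$ in the site, add up to at most
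$$
b\,2^{t_0}\sum_{a\ge1}\big(4k_0b\,n^{-0.4}\big)^a\le1 .
$$
One step spills at most $k_0$ of these sets. Indeed, there are at most $t_0$ points $v\in S$. If $v\notin S$, then $X_0\setminus S$ has at least $t$ points, so it determines $C$ and hence $v$. By the Chernoff bound and a union bound, with positive probability we never stop. After the empty core is processed, the blocks form an S$(t_0,k_0,n)$.
\hfill$\Box$

\vspace{0.3cm}
\noindent{\bf Proof of Corollary~\ref{cor:main}:}

The bound $O(k^4\log^3k)$ is immediate, and so is the bound $O\big(\binom kt\big)$ when $t=1$ or $d\le2$. For $t=2$, Theorem~\ref{thm:main} gives $O(k^{3/2}\log^3k)=O(k^2)$. In the remaining cases $r=\min(t,d)\ge3$, and it gives $O(r^2k^2\log^3k)$. This is $O(k^3)$ for $r\le4$ and $O(k^5)$ for $r\ge5$. Since $r\le k/2$, in both cases it is $O\big(\binom kr\big)$.
\hfill$\Box$

\section{Conclusion and Open Problems}
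\label{sec:end}

We have proved that the divisibility conditions for an S$(t,k,n)$ are sufficient once $\log n$ is at least an absolute constant times $\binom kt$. For $k=t+1$ the threshold is at most exponential in $t$, and for $k=t+2$ it is at most $t^{O(t)}$. No attempt was made to optimize the constants.

Our results are only upper bounds. The trades which we use have at least $2^t$ blocks, so a different idea is needed to decide whether $n_0(t,t+1)=2^{o(t)}$. For $k\ge t+3$, the bound is governed by the H-designs of Lemma~\ref{lem:H} and by the size of the classes in Section~\ref{sec:row}. It would be interesting to know whether $n_0(t,k)\le k^{O(t)}$ holds uniformly in $t$ and $k$.

\end{document}
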